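\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ttto}{\dashrightarrow}

\newtheorem{Th}{Theorem}
\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
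\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Retract rationality and the birational category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$R$-equivalence, retract rationality, universal torsors, zero-cycles.}
\subjclass[2020]{14E08, 14C25, 14G12, 14M22}

\begin{abstract}
The universal torsors over a geometrically rational surface need not be retract rational, even when they have a rational point. We show that this defect disappears on large symmetric powers: in characteristic $0$, if the surface has a zero-cycle of degree $1$, every universal torsor with a rational point over its Hilbert scheme of $n\gg0$ points is retract rational. We first prove that these torsors are trivial in the birational category of Kahn and Sujatha, and then construct a retraction. For an arbitrary smooth projective variety, we show that triviality in that category is equivalent to the existence of a retraction given by power series.
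\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a field of characteristic $0$, and let $S_b^{-1}\Sm$ be the category obtained from smooth $F$-varieties by inverting birational morphisms. Kahn and Sujatha \cite{ks} showed that its morphisms are $R$-equivalence classes. In particular, a smooth proper variety $V$ is isomorphic to the point exactly when $V(K)/R$ has one element for every extension $K/F$. We then call $V$ \emph{$R$-trivial}; other names are strongly linearly connected \cite{ks} and $\A^1$-connected \cite{am}. One has the implications
\[
\text{stably rational}\Rightarrow\text{retract rational}\Rightarrow R\text{-trivial}\Rightarrow\text{universally $CH_0$-trivial}.
\]
The first and the last are strict for rationally connected complex varieties \cite{glx,fl}. It is not known whether the middle one is. It is an equivalence for tori and, by a theorem of Sawant, for semisimple simply connected groups (see \cite{sawant}).

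These notions meet arithmetic in a question of Colliot-Th\'el\`ene and Sansuc \cite{cts}: is a universal torsor over a geometrically rational surface rational as soon as it has a rational point? For the applications to $R$-equivalence, to weak approximation and to the parametrisation of rational points, retract rationality would be enough. Tschinkel and Zhang \cite{tz} have answered the question positively for del Pezzo surfaces of degree $4$. In general the answer is negative, and even retract rationality fails \cite{neg}.

Our main result is that retract rationality does hold once the surface is replaced by a large symmetric power, with no condition on its degree or on its number of degenerate fibres. We write $X^{[n]}$ for the Hilbert scheme of $n$ points on a surface $X$; it is a smooth projective model of $\Sym^nX$.

\begin{Th}[cf. Th. \ref{t.Rtriv} and \S\ref{s.end}]\label{T1}
Let $X$ be a smooth projective geometrically rational $F$-surface with a zero-cycle of degree $1$. There is an integer $n_0$ such that, for $n\ge n_0$, every universal torsor over $X^{[n]}$ which has a rational point is retract rational. The same $n_0$ works over all extensions of $F$.
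\end{Th}

\begin{Th}[cf. \S\ref{s.app}]\label{T2}
Let $X$ be as above and $n\ge n_0$.\\
a) For any extension $K/F$, two points of $X^{[n]}(K)$ are $R$-equivalent if and only if their zero-cycles are rationally equivalent.\\
b) If $F$ is finitely generated over $\Q$, there are finitely many morphisms $\varphi_i:U_i\to X^{[n]}$, with $U_i$ open in an affine space, such that $X^{[n]}(F)=\bigcup_i\varphi_i(U_i(F))$. In particular $X^{[n]}(F)/R$ is finite.\\
c) If $F$ is a number field, each $R$-equivalence class of $X^{[n]}(F)$ is dense in the product of the corresponding classes of the $X^{[n]}(F_v)$.
\end{Th}

The proof of Theorem \ref{T1} goes through the middle implication above: we first show that the torsors are $R$-trivial, and then turn this into a retraction. We do not settle whether this can be done for every $R$-trivial variety. What we prove in general is that it can be done with power series in place of polynomials.

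\begin{Th}[cf. \S\ref{s.formal}]\label{T3}
Let $V\subseteq\P^N_F$ be a smooth projective variety with homogeneous ideal $I$. The following are equivalent:
\begin{enumerate}
\item[(i)] $V$ is $R$-trivial.
\item[(ii)] For every henselian local $F$-algebra $A$ and every prime ideal $\fp$ of $A$, the map $V(A_\fp)\to V(\kappa(\fp))$ is surjective.
\item[(iii)] There are $f_0,\dots,f_N\in F[[z_0,\dots,z_N]]$, not all in $IF[[z]]$, which satisfy the equations of $V$ and the congruences $z_if_j\equiv z_jf_i \bmod IF[[z]]$.
\end{enumerate}
\end{Th}

Condition (iii) with polynomials $f_i$ is equivalent to the retract rationality of $V$. Condition (ii) should be compared with Saltman's criterion \cite{saltman}, which involves all local rings.

Let us describe the method and its sources. A point of a universal torsor over $X^{[n]}$ is essentially a zero-cycle together with a trivialisation of a torsor under the N\'eron-Severi torus; we call this a \emph{framed cycle}. Bloch's $K$-theoretic method \cite{bloch} and Colliot-Th\'el\`ene's Hilbert Theorem 90 for $K_2$ \cite{ct83} show that every framed cycle of degree $0$ comes from functions on curves. On the other hand, adding a closed point to cycles of large degree is an isomorphism in $S_b^{-1}\Sm$. This comes from moving cycles in linear systems on curves, a technique which goes back to Coray \cite{coray}; see also \cite{ss,ct20} and, for the stable birational types of Hilbert schemes, \cite{porzio}. These two facts give $R$-triviality.

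Koll\'ar's smoothing of combs \cite{kollar} then provides two multivalued retractions, with $d+1$ and $d$ values respectively. The main step is to \emph{subtract} one from the other. This cannot be done in degree $n$, because the curves that are available do not pass through enough points. We first add many moving cycles of small degree, then subtract on a curve of large degree, and finally remove the auxiliary cycles one at a time. The outcome is a retraction from a smooth rational variety, and a theorem of Banecki \cite{banecki} concludes.

Section \ref{s1} recalls the results we use. Section \ref{s2} deals with arbitrary $R$-trivial varieties and contains the proof of Theorem \ref{T3}. Framed cycles are introduced in Section \ref{s3}, and the linear systems in Section \ref{s4}. We prove $R$-triviality in Section \ref{s5} and retract rationality in Section \ref{s6}. Section \ref{s7} gives the applications and some questions.

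\subsection*{Conventions}
All fields have characteristic $0$. Varieties are integral, separated and of finite type. ``Rational'' means rational over the base field, and ``general'' means in a suitable dense open subset. We identify a reduced finite subscheme with its zero-cycle.

\section{Preliminaries and notation}\label{s1}

\subsection{The birational category}
For a smooth variety $V$ over a field $K$, we write $\pi(V)=\Hom(\Spec K,V)$, computed in $S_b^{-1}\Sm(K)$. This is functorial for rational maps.

\begin{thm}[Kahn-Sujatha]\label{t.ks}
a) If $\bar V$ is a smooth compactification of $V$, then $\pi(V)=\bar V(K)/R$. In particular $\pi$ commutes with products.\\
b) A dominant morphism of smooth varieties with rational generic fibre is an isomorphism in $S_b^{-1}\Sm$.\\
c) A smooth projective variety $V$ is $R$-trivial if and only if its generic point is $R$-equivalent, over its function field, to a rational point. It is then rationally connected.
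\end{thm}

See \cite[Th. 1, Th. 3 and Th. 8.5.1]{ks}. We call a smooth variety $R$-trivial if a smooth projective model of it is.

\subsection{Retract rationality}
A variety is \emph{retract rational} if it has a dense open subset which is a retract of an open subset of an affine space. This property is a stable birational invariant, and it implies $R$-triviality.

\begin{thm}[Banecki \cite{banecki}]\label{t.ban}
Every rational point of a smooth retract rational variety over an infinite field has an open neighbourhood which is a retract of an open subset of an affine space.
\end{thm}

\begin{cor}\label{c.ban}
Let $\rho:Y\to T$ be a morphism of varieties with a rational section $s$. If $Y$ is smooth and rational, then $T$ is retract rational.
\end{cor}

\begin{proof}
Since $T$ is unirational, $s$ is defined at some rational point $a$. Let $Y'$ be a neighbourhood of $s(a)$ as in Theorem \ref{t.ban}, and let $T'=s^{-1}(Y')$. Then $T'$ is a retract of $Y'\cap\rho^{-1}(T')$, which is itself a retract of an open subset of an affine space.
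\end{proof}

\subsection{Large fields}
A field $L$ is \emph{large} if every $L$-variety with a smooth rational point has a dense set of rational points. Finite extensions of large fields are large. We use two examples: the fraction field of a henselian local domain which is not a field \cite{pop}, and a field whose absolute Galois group is a pro-$\ell$-group \cite{ct00}.

\begin{thm}[{Koll\'ar \cite[Th. 23]{kollar}}]\label{t.kol}
Let $V$ be a smooth projective rationally connected variety of dimension $\ge3$ over a large field. Two $R$-equivalent rational points of $V$ lie on a smooth rational curve on which the tangent bundle of $V$ is ample.
\end{thm}

\section{Retractions of $R$-trivial varieties}\label{s2}

\subsection{Interpolation}
The following statement is a standard application of the method of \cite{ghs,kollar}; compare \cite{hu}.

\begin{prop}\label{p.int}
Let $V$ be a smooth projective $R$-trivial variety over a large field $L$, and let $\Delta\subset\P^1_L$ be a reduced finite subscheme. Then any $L$-morphism $v:\Delta\to V$ extends to $\P^1_L$.
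\end{prop}

\begin{proof}
Choose $v_0\in V(L)$. Replacing $V$ by $V\times\P^3$, we may assume that $\dim V\ge3$ and that $v$ avoids $v_0$. For $P\in\Delta$, Theorem \ref{t.kol} gives a smooth rational curve $C_P\subset V_{L(P)}$ through $v_0$ and $v(P)$, with ample normal bundle $N_P$. Let $C\subset V\times\P^1$ be the union of $C_0=\{v_0\}\times\P^1$ and of the $C_P$, placed in the fibres over the points $P$. It is a nodal curve, whose smooth locus contains the graph $\Delta'$ of $v$.

The restriction of the normal bundle $N$ of $C$ to a component is obtained from the normal bundle of that component by allowing a simple pole at each node, in the direction of the other branch \cite[Lemma 2.6]{ghs}. Hence $N_{|C_0}$ is globally generated and $N_{|C_P}\simeq N_P\oplus\sO(1)$. In the exact sequence
\[
0\to\bigoplus_P N_{|C_P}(-2)\to N(-\Delta')\to N_{|C_0}\to0
\]
both outer terms have vanishing $H^1$. So $H^1(C,N(-\Delta'))=0$, and $N(-\Delta')$ is generated by its sections at the nodes. The Hilbert scheme of curves containing $\Delta'$ is therefore smooth at $[C]$, and the general member of the component through $[C]$ is a smooth curve. Since $L$ is large, there is such a member defined over $L$. It is connected and of degree $1$ over $\P^1$, so it is the graph of the required morphism.
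\end{proof}

\subsection{Proof of Theorem \ref{T3}}\label{s.formal}
(i) $\Rightarrow$ (ii). If $\fp$ is the maximal ideal $\fm$, this is Hensel's lemma. Otherwise, every element of $\kappa=\kappa(\fp)$ is a quotient of two elements of $\fm/\fp$. A given $x\in V(\kappa)$ is thus defined over a subfield $F(\bar a_1,\dots,\bar a_r)$, with $r\ge1$ and $a_i\in\fm-\fp$. The $\bar a_i$ are not units of the domain $A/\fp$, so they are transcendental over $F$. Say that $\bar a_1,\dots,\bar a_d$ is a transcendence basis of this subfield; then $d\ge1$.

Let $A_0$ be the henselisation of $F[z_1,\dots,z_d]$ at the origin. Since $A$ is henselian, $z_i\mapsto a_i$ defines a homomorphism $A_0\to A$. The composite $A_0\to\kappa$ is injective, because it is injective on $F[z_1,\dots,z_d]$ and $A_0$ is a domain algebraic over this ring. Hence $A_\fp$ contains the fraction field $L$ of $A_0$, which is large. The point $x$ is defined over a finite extension $L(\bar u)\subseteq\kappa$. By Proposition \ref{p.int} there is $f:\P^1_L\to V$ with $f(\bar u)=x$. If $u\in A_\fp$ lifts $\bar u$, then $f(u)$ lifts $x$.

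(ii) $\Rightarrow$ (iii). Let $A=F[[z]]$. The ideal $\fp=IA$ is prime, since the graded ring associated to $A/IA$ is the domain $F[z]/I$. Lift the point $(z_0:\dots:z_N)\in V(\kappa(\fp))$ and clear denominators.

(iii) $\Rightarrow$ (i). By \cite{hironaka}, there is a composition of blow-ups with regular centres $W\to\Spec A$, which is an isomorphism outside the common zeros of the $f_i$, such that $(f_0:\dots:f_N)$ defines a morphism $\varphi:W\to V$. Let $K=F(V)$ and let $\eta=(\eta_0:\dots:\eta_N)\in V(K)$ be the generic point. The homomorphism $A\to K[[s]]$, $z_i\mapsto s\eta_i$, has kernel $IA$. So this arc lifts to $W$, and by the congruences its composite with $\varphi$ is constant, equal to $\eta$. We get a $K$-point of the closed fibre $W_0$ which maps to $\eta$.

The fibres of each blow-up are projective spaces. It follows that $W_0(F)\ne\emptyset$ and that $W_0(K)/R$ has one element (see Gabber's Appendix B in \cite{ks}). Thus $\eta$ is $R$-equivalent to a point of $V(F)$, and Theorem \ref{t.ks} c) applies.\qed

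\begin{rk}
Over the complex numbers one may apply (ii) to the ring of convergent power series. So $V$ is $R$-trivial if and only if the projection of its affine cone onto $V$ extends to a germ of meromorphic map $(\mathbf{C}^{N+1},0)\ttto V$.
\end{rk}

\subsection{Multivalued retractions}
The next corollary is close to Merkurjev's notion of $\ell$-retract rationality \cite{merk}.

\begin{cor}\label{c.multi}
Let $T$ be a smooth $R$-trivial $F$-variety, $K=F(T)$, and let $t\in T(K)$ be the generic point. There exist an open subset $Y_0$ of an affine space, a point $y\in Y_0$ with residue field $K$, an integer $d\ge0$, finite \'etale covers $Y^+$, $Y^-$ of $Y_0$ of degrees $d^+=d+1$, $d^-=d$, and morphisms $f^\pm:Y^\pm\to T$ whose restrictions to the fibres over $y$ are the composites
\[
Y^\pm_y\to\Spec K\overset{t}{\longrightarrow}T.
\]
After shrinking $Y_0$ around $y$, the $f^\pm$ take values in any prescribed dense open subset of $T$.
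\end{cor}

\begin{proof}
Write $K=K_0(u)$, with $K_0/F$ purely transcendental and $u$ algebraic over $K_0$. This defines a closed point $y$ of $\A^1_{K_0}$. Let $\bar T$ be a smooth projective model of $T$. For a prime $\ell$, apply Proposition \ref{p.int} over the fixed field of a Sylow pro-$\ell$-subgroup of the absolute Galois group of $K_0$. We get a finite extension $E/K_0$ of degree prime to $\ell$ and a morphism $\P^1_E\to\bar T$ which restricts to $t$ on $\Spec(K\otimes_{K_0}E)$. The degrees so obtained have greatest common divisor $1$, so suitable products of these fields have degrees $d+1$ and $d$. It remains to spread out. For the last claim, remove from $Y_0$ the image of the closed set where $f^\pm$ leaves the given open subset; this image does not contain $y$.
\end{proof}

\section{Framed zero-cycles}\label{s3}

From now on $X$ is as in Theorem \ref{T1}. Let $S$ be the $F$-torus with character group $\Pic X_{\bar F}$. Since $X$ has a zero-cycle of degree $1$, it has a universal torsor $\sT\to X$ \cite[\S2.2]{cts}, which we fix. We write contracted products of $S$-torsors additively.

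\subsection{The torsors $T_m^\theta$}
Let $K/F$ be an extension. A zero-cycle $z$ on $X_K$, equal to $\sum n_xx$ over $\bar K$, defines by Galois descent an $S$-torsor $\sT(z)=\sum n_x\sT_x$ over $K$.

\begin{defn}
Let $\theta$ be an $S$-torsor over $K$. A \emph{framed cycle of type $\theta$} is a pair $t=(z,\tau)$, where $z$ is a zero-cycle on $X_K$ and $\tau:\theta\to\sT(z)$ is an isomorphism. We call $t$ effective, or reduced, if $z$ is.
\end{defn}

Framed cycles can be added and subtracted, together with their types. Those of degree $0$ and of trivial type form a group $\sZ(K)$, which is the group of Galois invariants of $\sZ(\bar K)$. An ordinary cycle $z$ will be regarded as a framed cycle of type $\sT(z)$.

The torsor $\sum_i pr_i^*\sT$ on $X^m$ is $\mathfrak S_m$-equivariant, and the stabilisers act trivially on its fibres. It therefore descends to $\Sym^mX$. We subtract $\theta$, pull back by the Hilbert-Chow morphism, and obtain an $S$-torsor
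\[
T_m^\theta\to X^{[m]}.
\]
Its points are subschemes of length $m$, with a framing of type $\theta$ of their cycle.

For $m\ge2$ we have $\Pic X^{[m]}_{\bar F}=\Pic X_{\bar F}\oplus\Z$, where the second summand is generated by the determinant of the tautological bundle \cite{fogarty}. So the universal torsors over $X^{[m]}$ are $\bG_m$-torsors over the $T_m^\theta$, for $\theta\in H^1(F,S)$. It is enough to prove Theorem \ref{T1} for the $T_n^\theta$.

\subsection{Principal framed cycles}
Let $C$ be a smooth projective curve with a morphism to $X_{\bar K}$, and let $f\in\bar K(C)^*$. A character $\lambda$ of $S$ transforms $\sT$ into a line bundle $L_\lambda$ of class $\lambda$. A point of $\sT(\sum n_xx)$ is the same as a family of nonzero vectors in the lines $\bigotimes_xL_{\lambda,x}^{\otimes n_x}$, multiplicative in $\lambda$. Choose a rational section $\sigma$ of $L_\lambda$ on $C$ whose divisor is disjoint from $\dv f$, and consider the vector
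\begin{equation}\label{eq.weil}
f(\dv\sigma)^{-1}\,\sigma(\dv f).
\end{equation}
By Weil reciprocity it does not depend on $\sigma$. We obtain a framed cycle $\partial f\in\sZ(\bar K)$, lying over the direct image of $\dv f$.

This construction is multiplicative in $f$ and Galois equivariant. Formula \eqref{eq.weil} also shows that it is algebraic in families of curves and of linear equivalences between relative divisors, since $\sigma$ can be chosen locally on the base.

\begin{prop}\label{p.princ}
For every extension $K/F$, the homomorphism
\[
\partial:\bigoplus_{C}K(C)^*\to\sZ(K)
\]
is surjective, where $C$ runs through the integral curves on $X_K$.
\end{prop}

\begin{proof}
Put $\bar X=X_{\bar K}$. We first work over $\bar K$. There $\partial$ maps the kernel of $\dv$ to $S(\bar K)$.

This map kills tame symbols. Indeed, let $(f_C)$ be the tame symbol of $\{a,b\}\in K_2\bar K(X)$, and let $\lambda$ be very ample. Take for $\sigma$ a global section of $L_\lambda$ whose divisor $\Lambda$ is smooth and meets the union of the divisors of $a$ and $b$ transversally, at smooth points. Since $\sum\dv f_C=0$, the product of the vectors \eqref{eq.weil} is the inverse of $\prod_Cf_C(\Lambda\cdot C)$. This is the product of all tame symbols of $\{a_{|\Lambda},b_{|\Lambda}\}$, which is $1$ by reciprocity on $\Lambda$.

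We thus get a homomorphism $H^1(\bar X,\sK_2)\to S(\bar K)$. Since $\bar X$ is rational, we have $H^0(\bar X,\sK_2)=K_2\bar K$ and $H^1(\bar X,\sK_2)=\Pic\bar X\otimes\bar K^*$ \cite{bloch}. Our homomorphism sends $C\otimes c$ to $\lambda\mapsto c^{-\lambda\cdot C}$. It is an isomorphism, because the intersection form is unimodular. As every zero-cycle of degree $0$ on $\bar X$ is rationally trivial, we have an exact sequence of Galois modules
\[
0\to K_2\bar K(X)/K_2\bar K\to\bigoplus_{C\subset\bar X}\bar K(C)^*\overset{\partial}{\longrightarrow}\sZ(\bar K)\to0.
\]
By \cite{ct83}, the group $H^1(K,K_2\bar K(X)/K_2\bar K)$ vanishes if $X$ has a $K$-point. By restriction and corestriction, it vanishes if $X$ has a zero-cycle of degree $1$. We conclude by taking invariants.
\end{proof}

\section{Linear systems}\label{s4}

\subsection{A reduction}
Blowing up a closed point of $X$ multiplies $S$ by a quasi-trivial torus. This does not change $H^1(F,S)$, nor the stable birational types of the $T_n^\theta$. If $T_n^\theta$ has a rational point, so does the corresponding torsor for the blow-up, because effective cycles lift. We may therefore assume that \emph{$\Pic X$ has rank at least $2$}.

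\subsection{Choice of the systems}
For a very ample divisor $D$, we write $g(D)$ for the genus of a smooth member of $|D|$.

\begin{lemma}\label{l.num}
For every $c\ge1$ there is an integer $m(c)$ with the following property. For each $m\ge m(c)$, there is a very ample divisor $D$ on $X$ such that
\begin{enumerate}
\item[(i)] $g(D)+c\le m\le\dim|D|-c$;
\item[(ii)] over any extension of $F$, every reduced finite subscheme of degree $\le c$ imposes independent conditions on $|D|$ and lies on a smooth member of $|D|$.
\end{enumerate}
\end{lemma}

We shall say that such a $D$ is \emph{adapted to $(m,c)$}.

\begin{proof}
There is a very ample $H$ on $X$ with $K_X\cdot H<0$. Indeed, over $\bar F$ there is a nef class which is negative on $K_X$; add a large multiple of it to an ample class, sum over the Galois conjugates and take a multiple. By the Hodge index theorem, there is a divisor $E$ with $E\cdot H=0$ and $E^2<0$.

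Let $a$ be the least positive integer with $a^2H^2\ge2m$, and let $b\ge0$ be the largest integer such that $D=aH+bE$ satisfies $D^2\ge2m$. When $m\to\infty$ we have $b=O(\sqrt a)$ and $D^2-2m=O(\sqrt a)$. Fix $k$ such that $kH+E$ is globally generated. For $m$ large,
\[
D=(a-kb)H+b(kH+E)
\]
is the sum of $(c+1)H$ and a globally generated divisor. So $D$ is very ample, and for $Z$ as in (ii), $Z$ imposes independent conditions and $\sI_Z(D)$ is globally generated. Bertini's theorem gives (ii). Finally $h^2(D)=0$, so that
\[
g(D)=1+\tfrac12(D^2+K_X\cdot D),\qquad \dim|D|\ge\tfrac12(D^2-K_X\cdot D).
\]
Since $-K_X\cdot D$ grows linearly with $a$, we get (i).
\end{proof}

\subsection{General position}

\begin{lemma}\label{l.gen}
Let $D$ be very ample. Let $Z$ be a reduced finite subscheme, possibly empty, which imposes independent conditions on $|D|$ and lies on a smooth member. Let $b\le\dim|D|-\deg Z$, and let $I_b$ be the variety of pairs $(C,W)$, where $C\in|D|$ is smooth and contains $Z$, and $W\subset C$ is reduced of degree $b$.

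Then $I_b$ is geometrically irreducible and $I_b\to X^{[b]}$ is dominant, with generic fibre an open subset of a projective space. For $(C,W)$ general, $W$ is disjoint from $Z$ and $Z\cup W$ imposes independent conditions on $|D|$; if $b\ge g(D)$, $W$ is moreover nonspecial on $C$.
\end{lemma}

\begin{proof}
Irreducibility and the last assertion are seen by projecting to $|D|$. The image of $H^0(\sI_Z(D))$ in $H^0(C,D)$ has dimension $\dim|D|-\deg Z\ge b$. So $b$ general points of $C$ impose independent conditions on it. Near such a pair, $I_b$ is an open subset of a projective bundle over an open subset of $X^{[b]}$.
\end{proof}

\subsection{The auxiliary cycles}\label{s.aux}
Choose a finite extension $F'/F$, of degree $e$, over which $X$ is rational and $S$ is split. Choose a trivialisation of $\sT$ over a dense affine open subset $U$ of $X_{F'}$. Let $M$ be the open subset of the Weil restriction $R_{F'/F}U$ where the $e$ conjugate points are distinct in $X$.

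The variety $M$ is rational. It parametrises reduced cycles of degree $e$, with a framing of trivial type given by the norm of our trivialisation, and $M\to X^{[e]}$ is \'etale. For $w=(p_1,\dots,p_j)\in M^j$, we also write $w$ for the framed cycle $p_1+\dots+p_j$, and $W$ for the underlying cycle. We set
\[
n_0=m(2e).
\]
The properties of $M$ just listed, and those of the divisors of Lemma \ref{l.num}, persist over any extension of $F$. Nothing else about them will be used, so $n_0$ will not depend on the base field.

\section{$R$-equivalence of framed cycles}\label{s5}

In \S\S\ref{s.class} and \ref{s.transl}, we work over an arbitrary extension $K$ of $F$.

\subsection{The class of a framed cycle}\label{s.class}
Addition of disjoint subschemes is a rational map $T_a^\theta\times T_b^{\theta'}\ttto T_{a+b}^{\theta+\theta'}$. It induces an addition on the sets $\pi(-)$.

\begin{lemma}\label{l.class}
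a) Let $t$ be an effective framed cycle of degree $m$ and type $\theta$. There are $K$-points of $T_m^\theta$ above $t$, and they all have the same class $[t]\in\pi(T_m^\theta)$.\\
b) We have $[t+t']=[t]+[t']$.\\
c) Let $C\subset X_K$ be an integral curve, let $f\in K(C)$ be transcendental over $K$, and let $z$ be the direct image of the polar divisor of $f$ on the normalisation of $C$. Then $[z+\partial f]=[z]$.
\end{lemma}

\begin{proof}
a) Since the torsor comes from $\Sym^mX$, we have to show that the subschemes with a given cycle form one $R$-equivalence class in the fibre of the Hilbert-Chow morphism. It suffices to see that, over any field $K'$, the scheme of ideals of a given colength in $K'[[u,v]]$ has one $R$-equivalence class.

This projective scheme is connected, and is the union of the Bia\l ynicki-Birula cells of a $\bG_m$-action with finitely many fixed points; the cells are affine spaces defined over $\Q$ \cite{es}. By connectedness, exactly one cell has dimension $0$. Each point is joined by an orbit to the fixed point of its cell. If that cell has positive dimension, it contains a nontrivial orbit defined over $\Q$, which leads to another fixed point. The weight of an ample linearisation is strictly monotone along these moves, so they end at the cell of dimension $0$.

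b) Resolve $X^{[a]}\times X^{[b]}\ttto X^{[a+b]}$ by blow-ups with smooth centres. Rational points lift to the resolution, and the resulting morphism lies over the addition of symmetric powers. Now pull back the torsors.

c) The framed cycles $z+\partial(1-s+sf)$, for $s\in\A^1$, are effective and generically reduced. Since the Hilbert-Chow morphism is proper, this family lifts to a morphism $\A^1\to T_m^{\sT(z)}$, with $m=\deg z$. Evaluate it at $0$ and $1$.
\end{proof}

\subsection{Translations}\label{s.transl}

\begin{prop}\label{p.transl}
Let $P\subset X_K$ be a reduced finite subscheme of degree $b\ge1$, and let $m\ge m(2b)$. Then the addition of $P$ is an isomorphism $T_m^\theta\to T_{m+b}^{\theta+\sT(P)}$ in $S_b^{-1}\Sm(K)$.
\end{prop}

\begin{proof}
Let $D$ be adapted to $(m,2b)$. Let $\Gamma_0$ be the variety of pairs $(t,C)$, where $t=(Z,\tau)\in T_m^\theta$ is reduced and disjoint from $P$, and $C\in|D|$ is a smooth curve containing $Z\cup P$ on which $Z$ is nonspecial. Let $\Gamma\to\Gamma_0$ be the bundle of nonzero $f\in H^0(C,\sO(Z+P))$. By Lemma \ref{l.gen} and Theorem \ref{t.ks} b), the morphisms $\Gamma\to\Gamma_0\to T_m^\theta$ are isomorphisms in $S_b^{-1}\Sm(K)$.

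Consider the morphism
\[
q:\Gamma\to T_{m+b}^{\theta+\sT(P)},\qquad (t,C,f)\mapsto t'=t+P+\partial f.
\]
By $(t,C,f)\mapsto(t',C,f^{-1})$, $\Gamma$ is birational to the variety of triples $(t',C,f')$, where $t'=(Z',\tau')$ is reduced, $C$ is smooth and contains $Z'$ and $P$, $Z'-P$ is nonspecial, and $0\ne f'\in H^0(C,\sO(Z'-P))$. Since $m\ge g(D)$ and $m+2b\le\dim|D|$, Lemma \ref{l.gen} shows that $q$ is dominant with rational generic fibre. So $q$ is an isomorphism in $S_b^{-1}\Sm(K)$ as well. Its composite with the section $f=1$ of $\Gamma\to\Gamma_0$ is $(t,C)\mapsto t+P$, whence the claim.
\end{proof}

\subsection{Triviality in the birational category}

\begin{thm}\label{t.Rtriv}
If $n\ge n_0$ and $T=T_n^\theta$ has an $F$-point, then $T$ is $R$-trivial.
\end{thm}

\begin{proof}
Let $K=F(T)$. Let $t$ and $t_0$ be the framed cycles over $K$ given by the generic point and by an $F$-point. By Proposition \ref{p.princ} we have $t-t_0=\sum\partial f_i$. Writing a constant as a quotient of two functions, we may assume that the $f_i$ are transcendental over $K$. Let $z_i$ be the polar cycle of $f_i$ and $z=\sum z_i$. Then $t+z=t_0+\sum(z_i+\partial f_i)$, so Lemma \ref{l.class} gives
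\[
[t]+[z]=[t_0]+[z].
\]
Let $P$ be a reduced cycle of degree $e$, and add $j[P]$ to both sides. If $j$ is large, Proposition \ref{p.transl} allows us to cancel the closed points of $z$ one after the other. Since $n\ge m(2e)$, it then allows us to cancel the $j$ copies of $P$. Hence $[t]=[t_0]$, and we conclude by Theorem \ref{t.ks} c).
\end{proof}

\section{Construction of the retraction}\label{s6}

\subsection{Accessible cycles}
Let $\sX_m=[X^m/\mathfrak S_m]$. This smooth Deligne-Mumford stack classifies the finite \'etale covers $Z\to Y$ of degree $m$ provided with a morphism $Z\to X$. It maps to $\Sym^mX$, and it contains the open subset of $X^{[m]}$ formed by the reduced subschemes. A \emph{framed family} over $Y$ is a morphism $Y\to\sX_m$ together with an isomorphism $\theta_Y\to\sT(Z)$, where $\theta$ is an $S$-torsor over $F$.

\begin{defn}
An effective framed cycle of degree $m$ over an extension $K$ of $F$ is \emph{accessible} (over $F$) if it is the value, at a $K$-point, of a framed family over a smooth $F$-rational variety $Y$ such that $Y\to\sX_m$ is smooth.
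\end{defn}

The cycles given by $K$-points of $M$ are accessible. A sum of accessible cycles is accessible, since $\sX_a\times\sX_b\to\sX_{a+b}$ is \'etale. The smoothness condition is what allows us to subtract as well, even when the supports overlap.

\begin{prop}\label{p.sub}
Let $t^+,t^-$ be accessible framed cycles over $K$, of degrees $m^+,m^-$ (we allow $t^-=0$). Let $D$ be a very ample divisor on $X$ with $m^++m^-\le\dim|D|$. Let $C\in|D|(K)$ be a smooth curve containing the supports of $t^\pm$, and let $f\in K(C)^*$. Assume that
\[
t=t^+-t^-+\partial f
\]
is effective and reduced, with support $Z$, and that
\begin{enumerate}
\item[(i)] $Z$ imposes independent conditions on $|D|$;
\item[(ii)] $Z$ and the support of $t^+$ are nonspecial divisors on $C$.
\end{enumerate}
Then $t$ is accessible.
\end{prop}

\begin{proof}
Let $Y$ be the product of the two rational varieties provided by the accessibility of $t^\pm$. It is smooth over $\sX=\sX_{m^+}\times\sX_{m^-}$. Let $\sC\to B$ be the family of smooth members of $|D|$. Let $\sI\subset\sX\times B$ be the closed substack where the two covers $Z^\pm$ map to the curve. It is the quotient of a fibre power of $\sC/B$ by a finite group, so it is smooth and irreducible. By Lemma \ref{l.gen}, $\sI\to\sX$ is dominant.

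The scheme $Y_1=Y\times_{\sX}\sI$ is smooth over $\sI$. Hence it is smooth, and each of its components meets the inverse image of the dense open substack where $\sI\to\sX$ is smooth. So each component dominates $Y$. The generic fibre of $Y_1\to Y$ is an open subset of a linear system. Therefore $Y_1$ is a smooth rational variety. Our data define a point $y_1\in Y_1(K)$.

Consider the line bundle $\sO(Z^+-Z^-)$ on the curve over $Y_1$. At $y_1$ it is isomorphic to $\sO_C(Z)$, so after shrinking $Y_1$ it is nonspecial on all fibres. Its sections then form a vector bundle over $Y_1$. Let $Y_2$ be the open subset of this bundle formed by the nonzero sections with reduced divisor. It is a smooth rational variety. The formula in the statement defines a framed family over $Y_2$, of degree $m=m^+-m^-$, and its value at $y_2=(y_1,f)$ is $t$.

It remains to see that $Y_2\to X^{[m]}$ is smooth at $y_2$. The morphism $\sI\to\Pic^m(\sC/B)$ given by $Z^+-Z^-$ is smooth at the image of $y_1$. Indeed, its codifferential relative to $B$ evaluates a $1$-form of $C$ at the points of $t^+$ and $t^-$, and this is injective by (ii). So $Y_1\to\Pic^m(\sC/B)$ is smooth at $y_1$. Now $Y_2$ is a $\bG_m$-torsor over an open subset of
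\[
Y_1\times_{\Pic^m(\sC/B)}\Div^m(\sC/B).
\]
Hence $Y_2\to\Div^m(\sC/B)$ is smooth at $y_2$. Finally $\Div^m(\sC/B)\to X^{[m]}$ is smooth at $(C,Z)$ by (i).
\end{proof}

\subsection{Cycles defined over the base field}

\begin{lemma}\label{l.const}
Let $t=(Z,\tau)$ be a reduced effective framed cycle of degree $n$, defined over $F$. Let $j$ be such that $N=n+je\ge m(n)$. Then $t+w$ is accessible for a Zariski dense set of $w\in M^j(F)$.
\end{lemma}

\begin{proof}
Let $D$ be adapted to $(N,n)$, so that $je\ge g(D)$ and $N+n\le\dim|D|$. Consider the triples $(w,C,f)$, where $w\in M^j$, the pair $(C,W)$ is general in the variety $I_{je}$ of Lemma \ref{l.gen}, and $0\ne f\in H^0(C,\sO(Z+W))$. They form a smooth rational variety $Y$, which parametrises the framed cycles $t'=t+w+\partial f$.

The morphism $Y\to X^{[N]}$ is dominant. To see this we may work over $\bar F$. Let $(C,Z')$ be general in $I_N$. Then $Z'-Z$ is a general divisor class of degree $je\ge g(D)$ on $C$. A general $W\in|Z'-Z|$ thus gives a general point $(C,W)$ of $I_{je}$, which comes from $M^j$. So $Y$ dominates $I_N$, and $I_N$ dominates $X^{[N]}$.

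At a general $F$-point $(w,C,f)$ of $Y$, the cycle $t'$ is therefore reduced and $Y\to X^{[N]}$ is smooth. So $t'$ is accessible. Now apply Proposition \ref{p.sub} to $t^+=t'$, $t^-=0$ and the function $f^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{s.end}
Let $n\ge n_0$ and assume that $T=T_n^\theta$ has a rational point. Put $K=F(T)$, and let $t=(Z,\tau)$ be the generic point. We shall prove that \emph{$t$ is accessible over $F$}. After shrinking the parameter variety $Y$, this gives a morphism $Y\to T$ with a rational section, and Corollary \ref{c.ban} concludes.

By Theorem \ref{t.Rtriv}, Corollary \ref{c.multi} applies to $T$; we keep its notation. Choose $j$, and then $j'$, such that
\[
N:=n+je\ge m(n),\qquad N':=N+j'e\ge m((2d+1)N).
\]
We shall use points $w=(p_1,\dots,p_j)\in M^j(K)$ and $w'=(p_{j+1},\dots,p_{j+j'})\in M^{j'}(K)$. Put $t_i=t+p_1+\dots+p_i$, and let $Z_i$ be its cycle. We proceed in four steps.

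\medskip
A) \emph{Choice of $w$ and $w'$.} For $1\le i\le j+j'$, let $D_i$ be adapted to $(n+(i-1)e,2e)$; this is possible because $n\ge n_0$. Consider the condition
\begin{enumerate}
\item[$(*)$] for all $i$, $Z_i$ is reduced, imposes independent conditions on $|D_i|$, and lies on a smooth $C_i\in|D_i|$ on which $Z_{i-1}$ is nonspecial.
\end{enumerate}
By Lemma \ref{l.gen} and the inequality $\deg Z_{i-1}\ge g(D_i)$, it holds on a dense open subset of $X^{[n]}\times M^{j+j'}$. Since $Z$ lies over the generic point of $X^{[n]}$, it holds for $(w,w')$ general in $M_K^{j+j'}$. The suitable $C_i$ form an open subset of a linear system, so they can be taken over $K$.

Apply Lemma \ref{l.const} with $K$ as base field. We may choose $w$ such that $t+w$ is accessible \emph{over $K$} and such that $(*)$ holds for general $w'$. Let $D$ be adapted to $(N',(2d+1)N)$; note that $j'e\ge g(D)$. By Lemma \ref{l.gen} applied to $Z_j$, we may choose $w'$ such that, in addition to $(*)$, $Z_{j+j'}$ imposes independent conditions on $|D|$ and is a nonspecial divisor on a smooth $C\in|D|(K)$.

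\medskip
B) \emph{The cycles $d^\pm(t+w)$ are accessible over $F$.} By A), $t+w$ is a value of a framed family over a smooth affine $K$-rational variety $\Sigma_K$, which is smooth over $(\sX_N)_K$. Spread this out to a framed family of type $\theta$ over an affine $T^\circ$-scheme $\Sigma$, where $T^\circ\subseteq T$ is dense and open, in such a way that $\Sigma\to T^\circ\times\sX_N$ is smooth. We may assume that $f^\pm$ takes values in $T^\circ$. Form the Weil restriction
\[
Y=R_{Y^\pm/Y_0}(Y^\pm\times_{T^\circ}\Sigma).
\]
\'Etale locally on $Y_0$, it is a fibre product of $d^\pm$ pull-backs of $\Sigma$, so it is smooth over $Y_0\times(\sX_N)^{d^\pm}$. The sum of the $d^\pm$ corresponding families descends to a framed family over $Y$, and $Y\to\sX_{d^\pm N}$ is smooth.

Each component of $Y^\pm$ meets the fibre over $y$, hence dominates $T$. The generic fibre of the smooth morphism $Y\to Y_0$ is thus a product of Weil restrictions of scalar extensions of $\Sigma_K$. It is rational, so $Y$ is an $F$-rational variety. Finally, the fibre of $Y$ over $y$ is the Weil restriction of $Y_y^\pm\times_K\Sigma_K$. The given $K$-point of $\Sigma_K$ defines a $K$-point of this fibre, where the family takes the value $d^\pm(t+w)$.

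\medskip
C) \emph{Subtraction.} By B), the framed cycles
\[
t^+=(d+1)(t+w)+w',\qquad t^-=d(t+w)
\]
are accessible. They are supported on $C$, and the sum of their degrees is $N'+2dN\le\dim|D|$. Proposition \ref{p.sub} with $f=1$ shows that $t^+-t^-=t_{j+j'}$ is accessible.

\medskip
D) \emph{Removal of the auxiliary cycles.} Suppose that $t_i$ is accessible, with $i\ge1$. So is $p_i$, and
\[
\deg t_i+\deg p_i=n+(i-1)e+2e\le\dim|D_i|.
\]
By $(*)$, Proposition \ref{p.sub} applies on $C_i$ with $t^+=t_i$, $t^-=p_i$ and $f=1$. Hence $t_{i-1}$ is accessible. By descending induction, $t$ is accessible.\qed

\section{Applications and open questions}\label{s7}

\subsection{Proof of Theorem \ref{T2}}\label{s.app}
A point of $X^{[n]}(K)$ with cycle $z$ lifts to $T_n^\theta(K)$ if and only if $\sT(z)\simeq\theta$.

a) $R$-equivalent points have rationally equivalent cycles. Conversely, if $z$ and $z'$ are rationally equivalent, the framings $\partial f$ show that $\sT(z)\simeq\sT(z')$. The two points then lift to the same torsor $T_n^\theta$, which is $R$-trivial by Theorem \ref{T1} over $K$. So they are $R$-equivalent. This also shows that the $R$-equivalence classes are exactly the nonempty images of the sets $T_n^\theta(K)$.

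b) Since $X^{[n]}$ is proper and $F$ is finitely generated, only finitely many $\theta\in H^1(F,S)$ satisfy $T_n^\theta(F)\ne\emptyset$ \cite[\S2.7]{cts}. By Theorems \ref{T1} and \ref{t.ban}, each $T_n^\theta(F)$ is covered by open subsets which are retracts of open subsets of affine spaces. Finitely many of them suffice, the Zariski topology being noetherian.

c) A smooth retract rational variety satisfies weak approximation. Apply this to $T_n^\theta$, and use the description of the classes given in a), over $F$ and over the $F_v$.\qed

\subsection{Open questions}
\begin{enumerate}
\item Can the power series of Theorem \ref{T3} (iii) always be replaced by polynomials? This is the question whether $R$-trivial varieties are retract rational. In Section \ref{s6}, the passage from Corollary \ref{c.multi} to a retraction depends on the addition of zero-cycles, for which we have no general substitute.
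\item Are the torsors of Theorem \ref{T1} stably rational?
\item What is the least possible $n_0$ for a given surface? In particular, can one take $n_0=1$ for cubic surfaces?
\end{enumerate}

\end{document}
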